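\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
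\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\pair}{\langle}{\rangle}

\title[Hyperbolicity of stability manifolds]{Hyperbolicity of the stability manifolds of Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every indecomposable Calabi--Yau triangulated category, every connected component of the space of Bridgeland stability conditions modulo $\C$ is complete Kobayashi hyperbolic. This follows from a Schwarz lemma whose constant depends only on the Calabi--Yau dimension and on the rank of the lattice. As an application, holomorphic families of stability conditions on such a category satisfy analogs of the regularity and monodromy theorems of Hodge theory.
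\end{abstract}
\maketitle

\section{Introduction}

Bridgeland \cite{Bri07} attaches to a triangulated category $\sD$ a complex manifold $\Stab(\sD)$, on which $\C$ acts freely. If $\sD$ is Calabi--Yau, mirror symmetry suggests that $\Stab(\sD)/\C$ is an enlargement of the Teichm\"uller space of the mirror \cite{Bri09b}. The evidence comes from the components that have been computed. An elliptic curve gives the upper half-plane. K3 surfaces \cite{Bri08}, Kleinian singularities \cite{Bri09a} and Rota's local orbifold elliptic quotients \cite{Rot} give covers of complements of root hyperplanes, and triangulated surfaces give spaces of quadratic differentials \cite{BS15}. All of these computations need detailed knowledge of the stable objects. Nothing comparable is available for the quintic threefold, although stability conditions are now known to exist on every smooth projective variety \cite{Li26}.

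It is natural to ask which features of these examples belong to all Calabi--Yau categories. The traditional candidates are topological: for instance, \cite[Conj.~1.6]{Rot} predicts connectedness and simple connectedness. There has been recent progress on these properties for K3 surfaces \cite{FLL,Con26}. In general, however, the topological expectations fail. The stability manifold of a very general quintic has infinitely many components \cite{Nor26}, and components of stability manifolds need not be contractible \cite{Hom26}.

In this paper we show that a complex-analytic feature of Teichm\"uller space does hold in general, namely Kobayashi hyperbolicity. The proof applies in every dimension and to every component, and it uses no description of the stable objects.

\subsection*{Summary of the results}

Fix a surjection $K(\sD)\to\Lambda$ onto a lattice of rank $r$, and let $\Stab(\sD)$ be the space of stability conditions with the support property with respect to $\Lambda$. We call $\sD$ \emph{indecomposable} if it is not an orthogonal direct sum of two non-zero triangulated subcategories.

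\begin{thm}[see \ref{thm_hyperbolic}]\label{thm_intro_hyp}
Let $\sD$ be an indecomposable Calabi--Yau category. Then every connected component of $\Stab(\sD)/\C$ is complete Kobayashi hyperbolic. In particular, every holomorphic map $\C\to\Stab(\sD)/\C$ is constant.
\end{thm}

This applies to $D^b(X)$ for every connected smooth projective variety $X$ with trivial canonical bundle. It also applies to the categories of \cite{Rot}, and to the $3$-Calabi--Yau category of every connected quiver with potential.

Theorem \ref{thm_intro_hyp} comes from a uniform estimate. A tangent vector to $\Stab(\sD)/\C$ at $\sigma=(Z,\PP)$ is represented by some $W\in\Hom(\Lambda,\C)$, and we define its length as
\begin{equation}\label{eq_rho}
\rho_\sigma(W)\coloneqq\sup_{A,B\ \sigma\text{-stable}}\abs*{\frac{W(A)}{Z(A)}-\frac{W(B)}{Z(B)}}.
\end{equation}
Up to a bounded factor, this is the infinitesimal form of Bridgeland's metric. We also introduce a continuous function $\delta\geq0$ on $\Stab(\sD)/\C$, the \emph{depth} (Def.~\ref{def_depth}). It is invariant under autoequivalences, and it measures how far $\sigma$ lies inside a cusp. Lastly, recall from \cite{IQ23} that the \emph{global dimension} $\gldim\sigma$ is the supremum of $\phi(B)-\phi(A)$ over semistable objects with $\Hom(A,B)\neq0$. By Serre duality, $\gldim\sigma\leq d$ for every stability condition on a $d$-Calabi--Yau category.

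\begin{thm}[ = \ref{thm_schwarz} ]\label{thm_intro_schwarz}
There is a constant $C=C(r,d)$ with the following property. Let $\sD$ be indecomposable, and let $f\colon\DD\to\Stab(\sD)/\C$ be a holomorphic map from the unit disc with $\gldim f(t)\leq d$ for all $t$. Then
\[ \rho(f'(0))\leq C\,\bigl(1+\delta(f(0))\bigr). \]
\end{thm}

For an indecomposable Calabi--Yau category, the Kobayashi--Royden metric $\kappa$ therefore satisfies
\begin{equation}\label{eq_comparison}
\frac{\rho}{C(1+\delta)}\leq\kappa\leq3\rho .
\end{equation}
This is a coarse analog of Royden's theorem that the Teichm\"uller and Kobayashi metrics agree \cite{Roy71a}.

In Hodge theory, the Schwarz lemma for period maps controls degenerations \cite{Sch73}. Theorem \ref{thm_intro_schwarz} plays the same role for stability conditions.

\begin{thm}[see \ref{thm_monodromy}]\label{thm_intro_monodromy}
Let $\sD$ be an indecomposable Calabi--Yau category and $\Phi\in\Aut(\sD)$. Let $f\colon\HH\to\Stab(\sD)/\C$ be holomorphic, with $f(z+1)=\Phi f(z)$. Then:
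\begin{enumerate}[(i)]
\item the central charge of $f$, suitably normalized, has a regular singularity at $e^{2\pi iz}=0$;
\item $\Phi$ has zero mass growth, and it acts quasi-unipotently on $\Lambda$.
\end{enumerate}
\end{thm}

Mirror symmetry predicts these properties for families whose central charges are periods of the mirror. Here they follow from the stability axioms and Serre duality alone.

\subsection*{Remarks and further problems}

\begin{remark}[The hypotheses]
If $\sD=\sD_1\oplus\sD_2$ and $\Lambda$ splits accordingly, the action of $\C$ on one summand produces entire curves. So, for numerical stability conditions on a Calabi--Yau category, hyperbolicity is equivalent to indecomposability. The bound on $\gldim$ cannot be dropped either, since $\Stab(\sD)/\C\simeq\C$ for the derived categories of $\mathbb P^1$ \cite{Oka06} and of the $A_2$ quiver \cite{BQS20}.

The factor $1+\delta$ has the correct order. For the $2$-Calabi--Yau category of type $A_2$, the component described in \cite{Bri09a} covers, modulo $\C$, the thrice-punctured sphere. Near a puncture $z=0$ one has $\rho\asymp\abs{dz/z}$, $\delta=\log\abs{1/z}+O(1)$, and $\kappa\asymp\rho/\delta$.
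\end{remark}

\begin{remark}[Related work]
Bridgeland's metric is complete by Woolf \cite{Woo12}, and its curvature is studied by Kikuta \cite{Kik}. Kawatani \cite{Kaw} constructs a hyperbolic metric for K3 surfaces of Picard rank one, and Fan, Kanazawa and Yau \cite{FKY} propose a Weil--Petersson metric. When a component has been computed, its hyperbolicity can often be read off from the answer. To our knowledge, no general result was available. Our theorems do not settle the topological conjecture of \cite{Rot}.

The proof borrows several ideas. We rescale a sequence of counterexamples as in Zalcman \cite{Zal75} and Brody \cite{Bro78}. We then pass to limits of subharmonic functions, as in the proofs of Picard's theorem by Eremenko and Sodin \cite{ES92} and Lewis \cite{Lew94}. Stable objects serve as local supporting functions in the sense of Ahlfors \cite{Ahl38}. The spectral curve of Section \ref{sec_spectral} is modelled on the ultralimit approach to WKB problems in \cite{KNPS15}. Sorting objects by the growth of their central charges is also the basis of \cite{HLJR}, where real paths in $\Stab(\sD)$ produce semiorthogonal decompositions.
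\end{remark}

The examples above leave open the following problem.

\begin{question}
Let $\sD$ be smooth and proper. Does a non-constant entire curve in $\Stab(\sD)/\C$ force a non-trivial semiorthogonal decomposition of $\sD$?
\end{question}

\subsection*{Structure of the paper}
Section \ref{sec_stab} collects the analytic properties of stability conditions that we need. Section \ref{sec_micro} shows that, in a family of bounded speed over a very large disc, central charges behave like sums of finitely many exponentials. It also contains the wall-crossing argument, which is the only direct use of the bound on $\gldim$. In Section \ref{sec_spectral} the exponents are assembled into a curve, and in Section \ref{sec_main} we apply Liouville's theorem to this curve and prove the main results.

\subsection*{Conventions}
A triangulated category is $d$-Calabi--Yau if it is $\Hom$-finite over a field and $[d]$ is a Serre functor. We write $\Aut(\sD)$ for the group of autoequivalences that induce an automorphism of $\Lambda$, and $V\coloneqq\Hom(\Lambda,\C)$. An element $a\in\C$ acts on $\Stab(\sD)$ by multiplying central charges by $e^a$. The constant $-\infty$ counts as subharmonic. We refer to \cite{Kob98} for hyperbolic manifolds.

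\section{Stability conditions}\label{sec_stab}

Let $\sigma=(Z,\PP)\in\Stab(\sD)$. Refining the Harder--Narasimhan filtration of an object $E$ by Jordan--H\"older filtrations gives finitely many stable objects. We call them the \emph{factors} of $E$, and count them with multiplicity. The \emph{mass} $m_\sigma(E)$ is the sum of $\abs{Z(A)}$ over the factors $A$, and $\phi^\pm_\sigma(E)$ are their extreme phases. By the support property,
\[ \norm{W}_\sigma\coloneqq\sup_{A\text{ stable}}\frac{\abs{W(A)}}{\abs{Z(A)}}=\sup_{E\neq0}\frac{\abs{W(E)}}{m_\sigma(E)} \]
is a norm on $V$. We use the following standard facts.
\begin{enumerate}
\item[(S1)] If $0<\eps<1/8$ and $\norm{\tilde Z-Z}_\sigma<\sin\pi\eps$, there is a unique $\tilde\sigma$ with central charge $\tilde Z$ such that $\abs{\phi^\pm_{\tilde\sigma}(E)-\phi^\pm_\sigma(E)}\leq\eps$ for all $E\neq0$. It depends continuously on $\tilde Z$. See \cite[Lemma 6.4, Thm.~7.1]{Bri07} and \cite[Lemma 4.5]{Bri08}.
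\item[(S2)] For a triangle $E\to F\to G$ one has $m_\sigma(F)\leq m_\sigma(E)+m_\sigma(G)$. See \cite[Prop.~3.3]{Ike21} and \cite{HLR26}.
\item[(S3)] Stability of a given object is an open condition. Over a compact subset of $\Stab(\sD)$, semistable objects of bounded mass have finitely many classes. If $\sigma_i\to\sigma$ and the objects $B_i$ are $\sigma_i$-semistable of a fixed class, then $B_i$ is $\sigma$-semistable for $i\gg0$. See \cite[\S9]{Bri08} and \cite[Prop.~3.3]{BM11}.
\end{enumerate}

\begin{lemma}\label{lem_lipschitz}
Along a piecewise smooth path $\sigma_s$, each of $\pi\phi^\pm(E)$, $\log m(E)$ and $\log\norm W$ varies by at most $\int\norm{Z'_s}_{\sigma_s}ds$.
\end{lemma}

\begin{proof}
Take $\sigma,\tilde\sigma$ as in (S1). If $E$ is $\sigma$-stable, then
\[ \cos(\pi\eps)\,m_{\tilde\sigma}(E)\leq\abs{\tilde Z(E)}\leq(1+\sin\pi\eps)\,m_\sigma(E). \]
If $E$ is $\tilde\sigma$-stable, then
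\[ \cos(\pi\eps)\,m_\sigma(E)\leq\abs{Z(E)}\leq m_{\tilde\sigma}(E)+\sin(\pi\eps)\,m_\sigma(E). \]
By (S2), $\abs{\log(m_{\tilde\sigma}(E)/m_\sigma(E))}\leq\pi\eps+O(\eps^2)$ for every $E\neq0$. Now subdivide the path.
\end{proof}

\subsection{Holomorphic families}

A \emph{family} is a holomorphic map $t\mapsto\sigma_t$ from a domain in $\C$ to $\Stab(\sD)$. We write $Z_t$, $m_t$, $\norm{\cdot}_t$, $\rho_t$ for the associated data, and call $\norm{Z'_t}_t$ the \emph{speed}. Put
\[ H_\sigma(W)\coloneqq\sup_{A\text{ stable}}\re\frac{W(A)}{Z(A)}. \]

\begin{lemma}\label{lem_psh}
The functions $\norm W_\sigma$, $H_\sigma(W)$ and $\rho_\sigma(W)$ are continuous in $(\sigma,W)$. If $\sigma_t$ is a family and $W_t\in V$ is holomorphic, then $\log\norm{W_t}_t$, $H_t(W_t)$ and $\log\rho_t(W_t)$ are subharmonic.
\end{lemma}

\begin{proof}
The norm is continuous by Lemma \ref{lem_lipschitz}. For $\eps>0$, so is
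\[ N_\eps(t)\coloneqq\sup_{E\neq0}\frac{\abs{W_t(E)}}{m_t(E)^{1+\eps}}. \]
This supremum may be taken over stable objects, and by (S3) it is attained. Suppose that it is attained at $t_0$ by a stable object $A$. Then $A$ is stable near $t_0$, and there
\[ \log N_\eps(t)\geq\log\abs{W_t(A)}-(1+\eps)\log\abs{Z_t(A)}, \]
with equality at $t_0$. The right side is subharmonic, so $\log N_\eps$ has the local sub-mean value property. Locally, we may rescale so that all masses are at least $1$. Then $N_\eps(t)$ increases to $\norm{W_t}_t$ as $\eps\to0$, so $\log\norm{W_t}_t$ is subharmonic.

The claims on $H$ follow, since $(\norm{Z+\eps W}_\sigma-1)/\eps\to H_\sigma(W)$ locally uniformly. Next,
\[ \rho_\sigma(W)=\max_\theta\bigl(H_\sigma(e^{i\theta}W)+H_\sigma(-e^{i\theta}W)\bigr), \]
so $\rho$ is continuous and $\rho_t(W_t)$ is subharmonic. The same holds for $\abs{e^{g(t)}}\rho_t(W_t)=\rho_t(e^{g(t)}W_t)$, for every polynomial $g$. Hence $\log\rho_t(W_t)$ is subharmonic.
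\end{proof}

The map $\Stab(\sD)\to\Stab(\sD)/\C$ is a holomorphic principal $\C$-bundle, so holomorphic discs lift to families. Formula \eqref{eq_rho} defines a continuous Finsler metric on the quotient; let $d_\rho$ be its length distance. Since
\begin{equation}\label{eq_quotient_norm}
\min_{a\in\C}\norm{W-aZ}_\sigma\leq\rho_\sigma(W),
\end{equation}
a path of $\rho$-length $L$ has lifts with $\int\norm{Z'_s}_{\sigma_s}ds\leq L+\eps$, for every $\eps>0$. We also need a holomorphic version of this fact. Its proof is the duality argument behind Nehari's theorem.

\begin{lemma}\label{lem_normalization}
Let $\sigma_t$ be a family defined near a closed disc, on which $\rho_t(Z'_t)\leq L$ for some $L>0$. Then there is a holomorphic function $\gamma$ on the open disc with $\norm{Z'_t-\gamma(t)Z_t}_t\leq3L$. Thus, acting by a primitive of $-\gamma$ produces a family of speed at most $3L$.
\end{lemma}

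\begin{proof}
We may assume that the disc is centered at $0$. Put $L'=3L/2$. By \eqref{eq_quotient_norm} and a partition of unity, there is a continuous function $\gamma_0$ on the boundary circle with $\norm{Z'_t-\gamma_0(t)Z_t}_t\leq L'$. If $g$ is a polynomial with $g(0)=0$, Lemma \ref{lem_psh} gives
\[ 0\leq\int H_t(gZ'_t)\,d\theta\leq\re\int g\gamma_0\,d\theta+L'\int\abs g\,d\theta. \]
Multiplying $g$ by constants of modulus one, we get $\abs{\int g\gamma_0\,d\theta}\leq L'\int\abs g\,d\theta$. By Hahn--Banach, there is a measurable function $\psi$ with $\abs\psi\leq L'$ and $\int g(\gamma_0-\psi)\,d\theta=0$ for all such $g$. So $\gamma_0-\psi$ is the boundary value of a bounded holomorphic function $\gamma$. The bounded subharmonic function $\norm{Z'_t-\gamma(t)Z_t}_t$ has radial limits at most $2L'$ almost everywhere. It is therefore at most $2L'=3L$.
\end{proof}

\subsection{Connected sets of objects and depth}

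Two objects $E,F$ \emph{interact} if $\Hom(E,F[i])\neq0$ or $\Hom(F,E[i])\neq0$ for some $i$. A set of non-zero objects is \emph{connected} if the graph defined by this relation is connected. We will often use that if $\Hom(E,F[i])\neq0$, then $\Hom(A,B[i])\neq0$ for some factors $A$ of $E$ and $B$ of $F$.

\begin{lemma}\label{lem_connected}
Let $\sigma\in\Stab(\sD)$.
\begin{enumerate}[(i)]
\item The factors of the members of a connected set of indecomposable objects form a connected set.
\item If $\sD$ is indecomposable, the set of all $\sigma$-stable objects is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the factors of $E$ lie in the union of two sets with no interaction between them. By induction on the length of the filtration, $E=E_1\oplus E_2$, where $E_i$ has the factors that lie in the $i$-th set. This proves (ii), and it shows that the factors of one indecomposable object form a connected set. Part (i) follows from the observation before the lemma.
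\end{proof}

Let $\abs\cdot_\sigma$ be the norm on $\Lambda_\C$ dual to $\norm\cdot_\sigma$, and put $\ell(\sigma)\coloneqq\min_{0\neq v\in\Lambda}\abs v_\sigma$. We have $\abs{[E]}_\sigma\leq m_\sigma(E)$. Since stable objects have non-zero classes, every non-zero object has mass at least $\ell(\sigma)$.

\begin{definition}\label{def_depth}
Let $\sD$ be indecomposable. The \emph{depth} of $\sigma$ is
\[ \delta(\sigma)\coloneqq\inf_{\sG}\ \max_{G\in\sG}\ \log\frac{m_\sigma(G)}{\ell(\sigma)}, \]
where $\sG$ runs over the finite connected sets of indecomposable objects whose classes span $\Lambda_\Q$.
\end{definition}

Stable objects are indecomposable and their classes generate $\Lambda$. So $0\leq\delta<\infty$ by Lemma \ref{lem_connected}(ii). The depth is invariant under $\C$ and $\Aut(\sD)$, and Lemma \ref{lem_lipschitz} gives
\begin{equation}\label{eq_depth_lipschitz}
\abs{\delta(\sigma)-\delta(\tilde\sigma)}\leq2d_\rho(\sigma,\tilde\sigma).
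\end{equation}

\begin{lemma}\label{lem_minkowski}
Suppose that the classes of $\sG$ span $\Lambda_\Q$, and that $m_\sigma(G)\leq m$ for all $G\in\sG$. Then, for all $W\in V$,
\[ \norm W_\sigma\leq r\cdot r!\,m^{r-1}\ell(\sigma)^{-r}\max_{G\in\sG}\abs{W(G)}. \]
\end{lemma}

\begin{proof}
Give $\Lambda$ covolume $1$. By Minkowski's theorem, the unit ball of $\abs\cdot_\sigma$ in $\Lambda_\R$ has volume at most $(2/\ell)^r$. Comparing it with an inscribed cross-polytope, we find $\abs{\det(v_1,\dots,v_r)}\leq r!\,\ell^{-r}\prod\abs{v_i}_\sigma$. Choose $G_1,\dots,G_r\in\sG$ with independent classes. By Cramer's rule, every object $A$ has $[A]=\sum c_i[G_i]$ with $\abs{c_i}\leq r!\,\ell^{-r}m^{r-1}m_\sigma(A)$.
\end{proof}

\section{Wall-crossing in families of bounded speed}\label{sec_micro}

\begin{notation}\label{not_ultra}
Fix a non-principal ultrafilter on the positive integers. Limits in $n$ are taken along it, and the expressions $o(\cdot)$, $O(\cdot)$ and ``almost all $n$'' refer to it. We work with a sequence of categories $\sD_n$, with lattices of the same rank $r$, and we usually suppress $n$. Thus an ``object'' is a sequence of objects, a ``bounded point'' is a bounded sequence in $\C$, and a ``member'' of a set is a sequence of members. An estimate with error $o(1)$ that holds for every sequence of choices holds uniformly in the choice, as one sees by making a nearly worst choice for each $n$.
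\end{notation}

Throughout this section, $\sigma_\zeta$ is a sequence of families on discs $\abs\zeta<R_n$ with $R_n\to\infty$, whose speed is at most a constant $c\geq1$. Write $\partial=d/d\zeta$. Lemma \ref{lem_lipschitz} gives $\norm{Z_{\zeta+s}}_\zeta\leq e^{c\abs s}$, and so Cauchy's estimate gives
\begin{equation}\label{eq_cauchy}
\norm{\partial^kZ_\zeta}_\zeta\leq k!\,e^c\qquad\text{for }\abs\zeta<R_n-1.
\end{equation}

\subsection{The spectrum}

For a bounded point $\zeta$ and a $\sigma_\zeta$-stable object $B$, define the entire function
\[ f_B(s)\coloneqq\lim\frac{Z_{\zeta+s}(B)}{Z_\zeta(B)}. \]

\begin{proposition}\label{prop_spectrum}
There is a non-empty finite set $S\subset\C$ such that, for every bounded point $\zeta$:
\begin{enumerate}[(i)]
\item every $\sigma_\zeta$-stable object $B$ has $f_B(s)=\sum_{\lambda\in S}w_\lambda(B)e^{\lambda s}$, where $w_\lambda(B)\geq0$ and $\sum_\lambda w_\lambda(B)=1$;
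\item for every $\lambda\in S$, some $\sigma_\zeta$-stable object $B$ has $w_\lambda(B)=1$.
\end{enumerate}
In particular, for every polynomial $p$,
\begin{equation}\label{eq_spectrum}
\lim\norm{p(\partial)Z_\zeta}_\zeta=\max_S\abs p,\qquad\lim\rho_\zeta(Z'_\zeta)=\diam S.
\end{equation}
\end{proposition}

\begin{proof}
Write $\pair{p,f}=(p(\partial)f)(0)$. The functions $\norm{p(\partial)Z_\zeta}_\zeta$ are subharmonic by Lemma \ref{lem_psh}. They are uniformly bounded and uniformly Lipschitz by \eqref{eq_cauchy} and Lemma \ref{lem_lipschitz}. Their limit is a bounded subharmonic function on $\C$, hence a constant $u_p$. So, for every bounded point $\zeta$,
\begin{equation}\label{eq_up}
u_p=\max_{B\ \sigma_\zeta\text{-stable}}\abs{\pair{p,f_B}}.
\end{equation}

The vectors $Z_0,\partial Z_0,\dots,\partial^rZ_0$ are linearly dependent. A limit of normalized relations is a polynomial $p_0\neq0$ of degree at most $r$ with $u_{p_0}=0$. It follows that every $f_B$ lies in the finite-dimensional space $\mathcal H$ of solutions of $p_0(\partial)f=0$. We embed $\mathcal H$ in $\C^r$ by $f\mapsto(f^{(k)}(0))_{0\leq k<r}$, and use the standard Hermitian norm.

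Let $K\subset\mathcal H$ be the closed convex hull of the $f_B$, where $B$ runs over the $\sigma_\zeta$-stable objects. It is compact, and $f(0)=1$ on $K$. By \eqref{eq_up},
\[ \max_{f\in K}\re\pair{p,f}=\lim_{\eps\downarrow0}\frac{u_{1+\eps p}-1}{\eps}, \]
so $K$ does not depend on $\zeta$.

\smallskip
\noindent\emph{Claim.} For every $a\in\mathcal H$, some point of $K$ at maximal distance from $a$ is an exponential $e^{\lambda s}$.
\smallskip

For a fixed $n$ and a $\sigma_\zeta$-semistable object $B$, put
\[ J(\zeta,B)=\left(\frac{\partial^kZ_\zeta(B)}{Z_\zeta(B)}\right)_{0\leq k<r},\qquad F(\zeta,B)=\abs{J(\zeta,B)-a}^2. \]
By \eqref{eq_cauchy}, $F$ is bounded by a constant $F_0$. Given $\eta>0$, choose $R$ with $\eta R^2>F_0+1$. Let $n$ be large, and let $m_*>0$ be a lower bound for all masses over $\abs\zeta\leq R$. Choose a $\sigma_0$-stable object $B_0$ with $F(0,B_0)\geq\sup F(0,\cdot)-1/n$, and then $\eps>0$ with $\eps\log(m_0(B_0)/m_*)\leq1/n$. Consider
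\[ F(\zeta,B)-\eta\abs\zeta^2-\eps\log\frac{\abs{Z_\zeta(B)}}{m_*}, \]
for $\abs\zeta\leq R$ and $B$ semistable at $\zeta$. By (S3) this attains a maximum, say at $(\zeta,B)$. The maximum is at least $\sup F(0,\cdot)-2/n$. Hence $\abs\zeta<R$, and $F(\zeta,B)\geq\sup F(0,\cdot)-2/n$.

The vector $J(\zeta,B)$ is a convex combination of the vectors of the factors of $B$, and these factors are no heavier than $B$. Since $F$ is convex in $J$, we may assume that $B$ is stable. Then $B$ stays stable near $\zeta$, and the Laplacian of our function is non-positive at $\zeta$. This says that $\abs{\partial J(\zeta,B)}^2\leq\eta$.

In the limit in $n$, we obtain $f\in K$ at maximal distance from $a$, with $\abs{f'-f'(0)f}^2\leq\eta$. Letting $\eta\to0$, we find such a point with $f'=f'(0)f$. This proves the claim.

Let $S$ be the finite set of those $\lambda$ with $e^{\lambda s}\in K$, and let $K'$ be the convex hull of these exponentials. Suppose that $K'\neq K$, and separate a point of $K$ from $K'$ by a real hyperplane. For $a$ far away along the normal direction, on the side of $K'$, that point is farther from $a$ than every point of $K'$. This contradicts the claim, so (i) holds. For (ii), apply \eqref{eq_up} to a polynomial which is $1$ at $\lambda$ and $0$ on the rest of $S$.
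\end{proof}

We call $S$ the \emph{spectrum}; by \eqref{eq_spectrum} it lies in $\abs\lambda\leq c$. A stable object $B$ is \emph{pure of type $\lambda$} if $w_\lambda(B)=1$. Let $p_\lambda$, for $\lambda\in S$, be the Lagrange interpolation polynomials of $S$. For $B$ stable at $\zeta$, put $m^\lambda_\zeta(B)\coloneqq\abs{p_\lambda(\partial)Z_\zeta(B)}$. Then
\begin{equation}\label{eq_partial_mass}
m^\lambda_\zeta(B)=(w_\lambda(B)+o(1))\,m_\zeta(B).
\end{equation}

\subsection{Factors of stable objects}

We call $h\in\C$ \emph{generic} if the numbers $e^{i\im(\lambda h)}$, for $\lambda\in S$, are pairwise distinct. Generic numbers are dense.

\begin{lemma}\label{lem_decay}
Let $\zeta$ and $h$ be bounded, and let $B$ be $\sigma_\zeta$-stable. In the following, factors are taken at $\zeta+h$.
\begin{enumerate}[(i)]
\item $m_{\zeta+h}(B)=\bigl(\sum_\lambda w_\lambda(B)\abs{e^{\lambda h}}+o(1)\bigr)m_\zeta(B)$.
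\item Every factor $A$ of $B$ has $m^\lambda_{\zeta+h}(A)\leq\abs{e^{\lambda h}}\,m^\lambda_\zeta(B)+o(m_\zeta(B))$ for all $\lambda$.
\item If $B$ is pure of type $\lambda$, it has a factor which is pure of type $\lambda$. In this case, every factor $A$ whose mass is not $o(m_\zeta(B))$ is pure of type $\lambda$. If moreover $\abs h\leq1/c$, such a factor has phase $\phi_\zeta(B)+\im(\lambda h)/\pi+o(1)$.
\item If $h$ is generic, $B$ has a pure factor of type $\lambda$ whenever $w_\lambda(B)>0$. Moreover, outside a set of factors of total mass $o(m_\zeta(B))$, every factor is pure.
\item If $w_\lambda(B)>0$, there is a $\sigma_{\zeta+h}$-stable object which is pure of type $\lambda$ and has mass at most $(\abs{e^{\lambda h}}+o(1))m_\zeta(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
To a factor $A$ attach the point $(x,\theta)\in\C^S\times\R$ given by
\[ x_\lambda=\frac{p_\lambda(\partial)Z_{\zeta+h}(A)}{Z_{\zeta+h}(A)},\qquad\theta=\pi\bigl(\phi_{\zeta+h}(A)-\phi_\zeta(B)\bigr), \]
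with weight $m_{\zeta+h}(A)/m_\zeta(B)$. The resulting measures have bounded support and bounded total mass. Let $\mu$ be their weak limit. On its support, $x$ lies in the standard real simplex by Proposition \ref{prop_spectrum}, and $\abs\theta\leq c\abs h$ by Lemma \ref{lem_lipschitz}. (In statements about $\mu$, we write $h$ for $\lim h$.) Applying $p_\lambda(\partial)Z_{\zeta+h}$ to $[B]=\sum[A]$ gives
\begin{equation}\label{eq_moment}
\int x_\lambda e^{i\theta}\,d\mu=w_\lambda(B)e^{\lambda h}.
\end{equation}
In particular $\int x_\lambda\,d\mu\geq w_\lambda(B)\abs{e^{\lambda h}}$. If $c\abs h\leq1$, taking real parts in \eqref{eq_moment} also yields
\[ \sum_Am^\lambda_{\zeta+h}(A)\leq\frac{\abs{e^{\lambda h}}}{\cos(c\abs h)}\,m^\lambda_\zeta(B)+o(m_\zeta(B)), \]
uniformly in $B$.

For a general $h$, move from $\zeta$ to $\zeta+h$ in $N$ equal steps, where $N$ is fixed and large. At each step, replace every object by its factors. The last inequality, together with \eqref{eq_partial_mass} and (S2), gives
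\[ \lim\frac{m_{\zeta+h}(B)}{m_\zeta(B)}\leq\cos(c\abs h/N)^{-N}\sum_\lambda w_\lambda(B)\abs{e^{\lambda h}}. \]
The left side equals $\sum_\lambda\int x_\lambda\,d\mu$. Letting $N\to\infty$, we conclude that $\int x_\lambda\,d\mu=w_\lambda(B)\abs{e^{\lambda h}}$ for each $\lambda$. This proves (i) and (ii).

Comparing with \eqref{eq_moment}, we see that $e^{i\theta}=e^{i\im(\lambda h)}$ almost everywhere on $\{x_\lambda>0\}$. If $B$ is pure or $h$ is generic, it follows that $\mu$ lives over the vertices of the simplex, with mass $w_\lambda(B)\abs{e^{\lambda h}}$ over the vertex $\lambda$. If this mass is positive, the factor closest to that vertex is pure of type $\lambda$. A factor whose mass is not $o(m_\zeta(B))$ gives an atom of $\mu$. If $\abs h\leq1/c$, both $\theta$ and $\im(\lambda h)$ lie in $[-1,1]$. This proves (iii) and the first part of (iv). For the second part, discard the factors whose $x$ is farther than $\eps_n$ from all vertices, with $\eps_n\to0$ slowly enough.

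For (v), take a pure factor of type $\lambda$ at $\zeta+h_0$, with $h_0$ generic. Take a pure factor of that object at $\zeta+h$, and apply (ii) twice.
\end{proof}

\begin{lemma}\label{lem_norm}
For every $W\neq0$ in $V$, there is $\beta\in S$ such that
\[ \norm W_\zeta\geq(\abs{e^{-\beta\zeta}}-o(1))\norm W_0\qquad\text{for all bounded }\zeta. \]
If $W=Z_0$, every $\beta\in S$ has this property.
\end{lemma}

\begin{proof}
If $A$ is $\sigma_h$-stable and pure of type $\beta$, Lemma \ref{lem_decay}(i) gives
\[ \norm W_\zeta\geq\frac{\abs{W(A)}}{m_\zeta(A)}=\bigl(\abs{e^{-\beta(\zeta-h)}}+o(1)\bigr)\frac{\abs{W(A)}}{m_h(A)}. \]
For $W=Z_0$, take $h=0$ and use Proposition \ref{prop_spectrum}(ii).

In general, choose a $\sigma_0$-stable object $B$ with $\abs{W(B)}=(1-o(1))\norm W_0\,m_0(B)$, and let $h$ be generic. The factors discarded in Lemma \ref{lem_decay}(iv) contribute $o(\norm W_0\,m_0(B))$ to $W(B)$. So some pure factor $A$ has $\abs{W(A)}/m_h(A)\geq(e^{-c\abs h}-o(1))\norm W_0$. This proves the inequality up to a factor $e^{-2c\abs h}$. Since $S$ is finite, one $\beta$ works for arbitrarily small $h$.
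\end{proof}

\subsection{Interaction between different types}

Pure objects of different types rotate at different speeds. If $\gldim$ is bounded, they can interact only for a bounded time, after which the interaction must pass to a much lighter factor. The next proposition records the consequence that we need.

A \emph{web} at $\zeta$ is a finite connected set of $\sigma_\zeta$-stable objects. Given $\alpha\in S$, we call a web \emph{$\alpha$-mixed} if it has a member with $w_\alpha>0$ and a member (possibly the same one) with $w_\alpha<1$. We call it \emph{$\alpha$-split} if it has a pure member of type $\alpha$ and a pure member of another type.

\begin{proposition}\label{prop_key}
Assume that $\gldim\sigma_\zeta\leq d$ for all $\zeta$ and $n$. Suppose that there is an $\alpha$-mixed web at $0$ whose members have mass at most $m$. Then there is $\beta\in S$ with the following property: at every bounded point $\zeta$, there is an $\alpha$-split web whose members have mass at most $(\abs{e^{\beta\zeta}}+o(1))\,m$.
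\end{proposition}

\begin{proof}
Rescale so that $m=1$, and call an object \emph{negligible} if its mass is $o(1)$. Call a web at $\zeta$ \emph{controlled} if all its members have $m^\lambda_\zeta\leq\abs{e^{\lambda\zeta}}+o(1)$ for all $\lambda$. Call it \emph{$\beta$-dominated} if, in addition, all its members have $m^\lambda_\zeta=o(1)$ for $\lambda\neq\beta$. The given web is controlled.

We move a web to another bounded point by taking all the factors of its members. The result is a web by Lemma \ref{lem_connected}(i). By Lemma \ref{lem_decay}, moving preserves being controlled, being $\beta$-dominated, and being $\alpha$-split. A generic move turns an $\alpha$-mixed web into an $\alpha$-split one. So it is enough to find, at one bounded point, a web which is $\alpha$-mixed and $\beta$-dominated for some $\beta$.

After a generic move, we have a controlled $\alpha$-split web. The real part of $p_\alpha(\partial)Z_\zeta/Z_\zeta$ is close to $1$ on one member and close to $0$ on another. By connectedness, there are interacting members $X,Y$ with $w_\alpha(X)\geq1/2\geq w_\alpha(Y)$. Every non-negligible member is pure, by Lemma \ref{lem_decay}(iv). So, if $X$ or $Y$ is negligible, the web $\{X,Y\}$ is $\alpha$-mixed and dominated, and we are done.

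Otherwise, $X$ is pure of type $\alpha$ and $Y$ is pure of some type $\beta\neq\alpha$. Assume that $\Hom(X,Y[i])\neq0$; a morphism in the other direction is treated in the same way. Fix $h$ with $\abs h\leq1/c$ and $\im((\beta-\alpha)h)\neq0$. Move by $h$, and choose factors $X'$ of $X$ and $Y'$ of $Y$ with $\Hom(X',Y'[i])\neq0$. If neither is negligible, Lemma \ref{lem_decay}(iii) shows that they are pure of types $\alpha$ and $\beta$, and that
\[ \phi(Y')-\phi(X')=\phi(Y)-\phi(X)+\frac1\pi\im((\beta-\alpha)h)+o(1). \]
In that case we replace $X,Y$ by $X',Y'$ and repeat. We always have $0\leq\phi(Y')+i-\phi(X')\leq d$. So, after a bounded number of steps, one of $X',Y'$ is negligible.

Let $\sF_X$ and $\sF_Y$ be the webs of factors of $X$ and $Y$ at this last step. The web $\sF_X$ is $\alpha$-dominated and has a pure member of type $\alpha$. The web $\sF_Y$ is $\beta$-dominated and has a pure member of type $\beta$.

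\smallskip
\noindent\emph{Case 1.} Suppose that $Y'$ is negligible. If $w_\alpha(Y')<1$, then $\sF_X\cup\{Y'\}$ is an $\alpha$-mixed, $\alpha$-dominated web. If $w_\alpha(Y')=1$, then $\sF_Y$ is $\alpha$-mixed.

\smallskip
\noindent\emph{Case 2.} Suppose that $X'$ is negligible. If $w_\alpha(X')>0$, then $\sF_Y\cup\{X'\}$ is an $\alpha$-mixed, $\beta$-dominated web. If $w_\alpha(X')=0$, then $\sF_X$ is $\alpha$-mixed.
\end{proof}

\section{The spectral curve}\label{sec_spectral}

In this section, $M=M_n\to\infty$, and $\sigma_t$ is a sequence of families on discs exhausting $\C$. We assume that
\begin{equation}\label{eq_fast}
\norm{Z'_t}_t/M\ \text{ is bounded on compact subsets of }\C,\text{ uniformly in }n.
\end{equation}
For every bounded point $\mathbf t=(t_n)$, the rescaled families $\zeta\mapsto\sigma_{\mathbf t+\zeta/M}$, $\abs\zeta<M$, have bounded speed. So Section \ref{sec_micro} applies to them. We denote their spectrum by $S(\mathbf t)$, and from now on we put $\partial=M^{-1}d/dt$.

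For a polynomial $p$, the functions $\norm{p(\partial)Z_t}_t$ are subharmonic, non-negative and locally uniformly bounded. Before choosing the ultrafilter, we pass to a subsequence along which they converge, in $L^1_{\mathrm{loc}}$ and almost everywhere, to a subharmonic function $P_p$ \cite[\S3.2]{Hor94}. We can do this for all $p$ with coefficients in $\Q(i)$. By \eqref{eq_cauchy} it then holds for all $p$, with one exceptional null set. Hartogs' lemma \cite[\S3.2]{Hor94} and \eqref{eq_spectrum} give
\begin{equation}\label{eq_hartogs}
\max_{S(\mathbf t)}\abs p\leq P_p(\lim\mathbf t).
\end{equation}

\subsection{Holomorphic dependence of the spectrum}

We use the following special case of the structure theorem for maximum modulus algebras, due to Bishop and to Aupetit and Wermer.

\begin{thm}[{\cite[Ch.~11]{AW98}}]\label{thm_AW}
Let $\Gamma\subset\C^2$ be a closed set on which the projection $(t,\lambda)\mapsto t$ is proper and surjective. Assume that:
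\begin{enumerate}[(a)]
\item for every polynomial $q(t,\lambda)$ and every disc, the values of $\abs q$ on $\Gamma$ over the disc are bounded by its maximum on $\Gamma$ over the boundary circle;
\item the fibers of $\Gamma$ have at most $r$ points over a set of positive measure.
\end{enumerate}
Then there are an integer $k$ and a closed discrete set $\Sigma\subset\C$ such that, over every disc disjoint from $\Sigma$, the set $\Gamma$ is the disjoint union of the graphs of $k$ holomorphic functions.
\end{thm}

\begin{proposition}\label{prop_curve}
There are $k\geq1$ and a closed discrete set $\Sigma\subset\C$ with the following property. On every open disc $U$ disjoint from $\Sigma$, there are holomorphic functions $\lambda_1,\dots,\lambda_k$, with distinct values at each point, such that
\[ S(\mathbf t)=\{\lambda_1(t),\dots,\lambda_k(t)\}\qquad\text{whenever }t=\lim\mathbf t\in U. \]
If $k=1$, then $\rho_0(Z'_0)=o(M)$.
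\end{proposition}

\begin{proof}
Let $\Gamma$ be the closure of the set of pairs $(\lim\mathbf t,\lambda)$ with $\lambda\in S(\mathbf t)$. It is proper and surjective over $\C$ by \eqref{eq_fast}. For a polynomial $q(t,\lambda)$, the function $\norm{q(t,\partial)Z_t}_t$ is subharmonic. Its limit at $\mathbf t$ is the maximum of $\abs{q(\lim\mathbf t,\cdot)}$ on $S(\mathbf t)$. So (a) follows from the maximum principle.

Let $t$ be outside the exceptional null set. As in the proof of Proposition \ref{prop_spectrum}, there is $p\neq0$ of degree at most $r$ with $\norm{p(\partial)Z_t}_t\to0$, and then $P_p(t)=0$. Since $P_p$ is upper semicontinuous, \eqref{eq_hartogs} shows that $p$ vanishes on the fiber of $\Gamma$ over $t$. This proves (b).

Theorem \ref{thm_AW} now provides $\Sigma$ and the functions $\lambda_j$, with $S(\mathbf t)\subset\{\lambda_1(t),\dots,\lambda_k(t)\}$. Let $p_j(t,\cdot)$ be the Lagrange polynomials of this set. The function $\norm{p_j(t,\partial)Z_t}_t$ is continuous, and it is within $o(1)$ of $\{0,1\}$ uniformly on compact subsets of $U$. As $U$ is connected, $\lambda_j(t)$ belongs to $S(\mathbf t)$ either for all $\mathbf t$ with limit in $U$ or for none. The second case is impossible, because the graph of $\lambda_j$ is open in $\Gamma$.

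If $k=1$, then \eqref{eq_spectrum} gives $\rho_t(Z'_t)=o(M)$ uniformly on any circle around $0$ that avoids $\Sigma$. The last claim follows from the maximum principle.
\end{proof}

\subsection{Superharmonic limits}

Fix an open disc $U$ whose closure avoids $\Sigma$.

\begin{definition}
Let $u=(u_n)$ be a sequence of real functions on $U$, and let $\mathbf t$ have limit $t\in U$. An index $j$ is a \emph{slope} of $u$ at $\mathbf t$ if
\[ u(\mathbf t+\zeta/M)-u(\mathbf t)\leq\re(\lambda_j(t)\zeta)+o(1)\qquad\text{for all bounded }\zeta. \]
We call $u$ \emph{admissible} if it has a slope at every such $\mathbf t$. We write $\bar u\coloneqq\lim u/M$.
\end{definition}

\begin{lemma}\label{lem_admissible}
Let $u$ be admissible.
\begin{enumerate}[(i)]
\item Let $[t,t']\subset U$ be a segment with unit direction $e$, at each point of which the numbers $\re(\lambda_ie)$ are pairwise distinct. If $j$ is a slope of $u$ at the constant sequence $t$, then
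\[ \lim\frac{u(t')-u(t)}M\leq\re\int_t^{t'}\lambda_j(s)\,ds. \]
\item Either $\bar u$ is identically $\pm\infty$, or it is continuous and superharmonic. In both cases $\lim u(\mathbf t)/M=\bar u(\lim\mathbf t)$.
\item If $\bar u$ is finite and the same index $j$ is a slope at every $\mathbf t$, then $\bar u$ is the real part of a primitive of $\lambda_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a compact convex subset of $U$, and $\eps>0$. For almost all $n$, every point $s$ of this set has an index $j(s)$ with
\begin{equation}\label{eq_step}
u_n(s+\zeta/M)-u_n(s)\leq\re(\lambda_{j(s)}(s)\zeta)+\eps\qquad\text{for all }\abs\zeta\leq1.
\end{equation}
Indeed, a sequence of points violating this would have no slope. Summing \eqref{eq_step} along segments gives $\abs{u(s)-u(s')}=O(M\abs{s-s'}+1)$. This proves everything in (ii) except superharmonicity. In the situation of (iii), we can take $j(s)=j$ throughout. Summing in both directions along a segment and letting $\eps\to0$ proves (iii).

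For (i), number the branches so that $\re(\lambda_1e)<\dots<\re(\lambda_ke)$ on the segment. Take $3\eps$ smaller than all the gaps between these functions. Put $s_l=t+le/M$ and $j_l=j(s_l)$, where we may choose $j_0=j$. Add \eqref{eq_step} for the step from $s_l$ to $s_{l+1}$ and for the step back. The result is
\[ \re(\lambda_{j_{l+1}}(s_{l+1})e)\leq\re(\lambda_{j_l}(s_l)e)+2\eps. \]
For almost all $n$, this forces $j_{l+1}\leq j_l$ for every $l$. So $j_l\leq j$ throughout. Summing \eqref{eq_step} and letting $\eps\to0$ gives (i).

Finally, let $\bar u$ be finite and $t\in U$. Choose $e$ such that short segments from $t$ in the four directions $\pm e,\pm ie$ satisfy the hypothesis of (i). Then there is a harmonic function $g$ with $\bar u\leq g$ on these segments and $\bar u(t)=g(t)$. Let $g_1$ be harmonic near $t$ and let $\eta>0$. If $\bar u(s)-g_1(s)-\eta\abs s^2$ had a local minimum at $t$, then $g(s)-g_1(s)-\eta\abs s^2$ would have non-negative second derivatives at $t$ in two orthogonal directions. But its Laplacian is $-4\eta$. So such local minima do not exist, and $\bar u$ is superharmonic.
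\end{proof}

\section{Holomorphic curves in \texorpdfstring{$\Stab(\sD)/\C$}{Stab(D)/C}}\label{sec_main}

\subsection{The spectral curve has one sheet}

\begin{proposition}\label{prop_one_sheet}
In the setting of Section \ref{sec_spectral}, assume that the categories $\sD_n$ are indecomposable, that $\gldim\sigma_t\leq d$ throughout, and that $\delta(\sigma_0)=O(M)$. Then $k=1$.
\end{proposition}

\begin{proof}
Suppose that $k\geq2$. Rescale so that $\ell(\sigma_0)=1$. Then all masses are at least $e^{-O(M)}$ on compact sets. Let $U$ be an open disc whose closure avoids $\Sigma$. For $t\in U$ and a $\sigma_t$-stable object $A$, put
\[ x_j(A)\coloneqq\re\frac{p_j(t,\partial)Z_t(A)}{Z_t(A)}. \]
Along any sequence of points with limit in $U$, this converges to the weight $w_{\lambda_j}(A)$. Define
\begin{align*}
a_j(t)&\coloneqq\min\{\log m_t(A)\mid x_j(A)\geq1/2\},\\
b_j(t)&\coloneqq\min\{\log\max(m_t(A),m_t(B))\mid A,B\text{ interact},\ x_j(A)\geq1/2>x_j(B)\},
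\end{align*}
where $A$ and $B$ are $\sigma_t$-stable. For almost all $n$ and all $t\in U$, both sets are non-empty by Proposition \ref{prop_spectrum}(ii) and Lemma \ref{lem_connected}(ii). The minima exist by (S3). Informally, $a_j$ is the scale at which the $j$-th sheet appears, and $b_j$ is the scale at which it first interacts with another sheet.

A pair realizing $b_j$ is a $\lambda_j$-mixed web. Conversely, a $\lambda_j$-split web is connected, so it contains a pair as in the definition of $b_j$. Thus Proposition \ref{prop_key} shows that $b_j$ is admissible. Taking $\zeta=0$ there, we also obtain
\begin{equation}\label{eq_mixed}
b_j(\mathbf t)\leq\max_{A\in\sF}\log m_{\mathbf t}(A)+o(1)\quad\text{for every $\lambda_j$-mixed web $\sF$ at $\mathbf t$.}
\end{equation}
By Lemma \ref{lem_decay}(v), $j$ is a slope of $a_j$ everywhere. Clearly $-\infty<\bar a_j\leq\bar b_j$.

\smallskip
\noindent\emph{Step 1. If $\bar b_j$ is finite, it is the real part of a primitive of $\lambda_j$.}

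If $\bar b_j$ is finite, put $g_j=\bar b_j-\bar a_j$. By Lemma \ref{lem_admissible}, $\bar a_j$ is the real part of a primitive of $\lambda_j$, and $g_j$ is non-negative, continuous and superharmonic. If $\bar b_j\equiv\infty$, put $g_j=\infty$. Each $e^{-g_j}$ is subharmonic, with values in $[0,1]$.

The sum $\sum_je^{-g_j}$ does not depend on $U$ or on the numbering of the sheets. It is therefore a bounded subharmonic function on $\C\setminus\Sigma$. It extends across $\Sigma$, and so it is constant. Hence each $e^{-g_j}$ is harmonic on $U$. If $g_j$ is finite, it is then smooth, and $\abs{\nabla g_j}^2=\Delta g_j\leq0$. So $g_j$ is constant.

\smallskip
\noindent\emph{Step 2. We have $\bar b_j\equiv\infty$ for all $j$.}

Fix $t\in U$, and let $A,B$ realize $b_j(t)$. Since $w_{\lambda_j}(B)\leq1/2$, there is $i\neq j$ with $w_{\lambda_i}(B)>0$. Also $w_{\lambda_i}(A)\leq1/2$. So $\{A,B\}$ is $\lambda_i$-mixed, and \eqref{eq_mixed} gives $\bar b_i(t)\leq\bar b_j(t)$. Thus $\min_j\bar b_j(t)$ is attained by at least two indices, at every $t\in U$. By Step 1, two finite functions $\bar b_i,\bar b_j$ with $i\neq j$ agree only on a nowhere dense closed set. So none of them is finite.

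\smallskip
\noindent\emph{Step 3. For all $t,t'\in\C$,}
\begin{equation}\label{eq_symmetric}
\lim\frac1M\bigl(\log\norm{Z_t}_{t'}+\log\norm{Z_{t'}}_t\bigr)\leq0.
\end{equation}

Since $\delta(\sigma_0)=O(M)$, there is a set $\sG$ as in Definition \ref{def_depth} whose members have $\sigma_0$-mass $e^{O(M)}$. Put $u(t)=\max_{G\in\sG}\log m_t(G)$. By Lemma \ref{lem_lipschitz}, $u/M$ converges locally uniformly to a locally Lipschitz function $\bar u$ on $\C$.

Let $\mathbf t$ have limit in $U$. The factors of the members of $\sG$ at $\mathbf t$ form a web with masses $e^{O(M)}$. By \eqref{eq_mixed}, Step 2 and Lemma \ref{lem_admissible}(ii), this web is not $\lambda_j$-mixed for any $j$. So all its members are pure of one type $\lambda_j$. By Lemma \ref{lem_decay}(i) and (S2), this $j$ is a slope of $u$ at $\mathbf t$. Hence $u$ is admissible on every $U$. It follows that $\bar u$ is superharmonic on $\C\setminus\Sigma$, and so on $\C$ by continuity.

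Fix $t'$, and consider the subharmonic functions
\[ \psi(t)=\frac1M\log\norm{Z_t}_{t'}-\bar u(t)+\bar u(t'). \]
We have $\abs{Z_t(G)}\leq e^{u(t)}$ for $G\in\sG$. So Lemma \ref{lem_minkowski} at $\sigma_{t'}$ gives $\psi\leq L+o(1)$ on every compact set, with a constant $L\geq0$ that does not depend on the set. By Lemma \ref{lem_lipschitz}, also $\psi(t)\leq L'\abs{t-t'}$ for $\abs{t-t'}\leq1$, with a constant $L'$. The maximum principle on the annulus $\eps\leq\abs{t-t'}\leq R$ gives
\[ \lim\psi(t)\leq L'\eps+L\,\frac{\log(\abs{t-t'}/\eps)}{\log(R/\eps)}. \]
Let $R\to\infty$ and then $\eps\to0$. We find $\lim M^{-1}\log\norm{Z_t}_{t'}\leq\bar u(t)-\bar u(t')$. Exchanging $t$ and $t'$ and adding proves \eqref{eq_symmetric}.

\smallskip
\noindent\emph{Step 4. Conclusion.}

Choose a segment $[t,t']\subset U$ as in Lemma \ref{lem_admissible}(i), with $t\neq t'$. By Lemma \ref{lem_norm}, the function $s\mapsto-\log\norm{Z_t}_s$ is admissible, and every index is a slope of it at $t$. It vanishes at $t$. The same holds with $t'$ in place of $t$. So, for all $i$ and $j$,
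\[ -\lim\frac1M\log\norm{Z_t}_{t'}\leq\re\int_t^{t'}\lambda_i\,ds,\qquad-\lim\frac1M\log\norm{Z_{t'}}_t\leq-\re\int_t^{t'}\lambda_j\,ds. \]
By \eqref{eq_symmetric}, $\re\int_t^{t'}(\lambda_i-\lambda_j)\,ds\geq0$ for all $i,j$. By symmetry these numbers all vanish. This is impossible for $i\neq j$, since $\re((\lambda_i-\lambda_j)e)$ has no zero on the segment.
\end{proof}

\subsection{Proof of main results}

\begin{thm}\label{thm_schwarz}
There is a constant $C=C(r,d)$ with the following property. Let $\sD$ be indecomposable, and let $f\colon\DD\to\Stab(\sD)/\C$ be holomorphic, with $\gldim f(t)\leq d$ for all $t$. Then $\rho(f'(0))\leq C(1+\delta(f(0)))$.
\end{thm}

\begin{proof}
Otherwise, there are categories $\sD_n$ and maps $f_n$ for which the continuous functions
\[ h_n(t)=\frac{\rho(f_n'(t))}{n+\delta(f_n(t))} \]
satisfy $h_n(0)\geq n$. Let $t_n$ maximize $(1/2-\abs t)h_n(t)$ on $\abs t\leq1/2$. Then $h_n\leq2h_n(t_n)$ on the disc of radius $(1/2-\abs{t_n})/2$ around $t_n$. Replace $f_n(t)$ by $f_n(t_n+t/h_n(t_n))$. The new maps are defined on discs of radius $R_n\geq n/4$, and the new functions $h_n$ satisfy $h_n\leq2$ and $h_n(0)=1$.

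Put $M=n+\delta(f_n(0))$. By \eqref{eq_depth_lipschitz} and Gr\"onwall's inequality, $n+\delta(f_n(t))\leq Me^{4\abs t}$. Therefore
\[ \rho(f_n'(0))=M,\qquad\rho(f_n'(t))\leq2Me^{4\abs t},\qquad\delta(f_n(0))\leq M. \]

Next we find lifts satisfying \eqref{eq_fast}. Start from arbitrary holomorphic lifts. For each integer $1\leq l<R_n$, Lemma \ref{lem_normalization} gives a function $\gamma_l$ on $\abs t<l$ with $\norm{Z'_t-\gamma_lZ_t}_t\leq6Me^{4l}$. Then $\abs{\gamma_{l+1}-\gamma_l}\leq12Me^{4l+4}$ on $\abs t<l$. So $\gamma_{l+1}-\gamma_l$ has a Taylor polynomial $q_l$, of degree depending only on $l$, with
\[ \abs{\gamma_{l+1}-\gamma_l-q_l}\leq2^{-l}M\qquad\text{on }\abs t\leq l-1. \]
The coefficients of $q_l/M$ are bounded independently of $n$. Let $N$ be the largest integer below $R_n$, and put $\gamma=\gamma_N-\sum_{i<N}q_i$. On $\abs t\leq l-1$, the difference
\[ \gamma-\gamma_l=\sum_{l\leq i<N}(\gamma_{i+1}-\gamma_i-q_i)-\sum_{i<l}q_i \]
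is bounded by $M$ times a constant depending only on $l$. After acting by a primitive of $-\gamma$, our lifts satisfy \eqref{eq_fast}.

Propositions \ref{prop_one_sheet} and \ref{prop_curve} now give $\rho(f_n'(0))=o(M)$, a contradiction.
\end{proof}

Recall that the Kobayashi--Royden length $\kappa(\xi)$ of a tangent vector is the infimum of $1/R$ over holomorphic maps $f$ from $\DD$ with $f'(0)=R\xi$. Its length distance $d_\kappa$ is the Kobayashi pseudodistance \cite{Roy71b}.

\begin{thm}\label{thm_hyperbolic}
Let $\sD$ be indecomposable, and let $\sN$ be a component of $\Stab(\sD)/\C$ on which $\gldim\leq d$; for instance, any component if $\sD$ is $d$-Calabi--Yau. Then \eqref{eq_comparison} holds on $\sN$, and
\begin{equation}\label{eq_distance}
\frac1{2C}\log\left(1+\frac{2d_\rho(\sigma,\tilde\sigma)}{1+\delta(\sigma)}\right)\leq d_\kappa(\sigma,\tilde\sigma)\leq3d_\rho(\sigma,\tilde\sigma).
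\end{equation}
In particular, $\sN$ is complete Kobayashi hyperbolic.
\end{thm}

\begin{proof}
The lower bound in \eqref{eq_comparison} is Theorem \ref{thm_schwarz}. By \eqref{eq_quotient_norm}, a tangent vector of $\rho$-length $1$ is represented by some $W$ with $\norm W_\sigma\leq1$. By (S1), the disc $Z+tW$, $\abs t<1/3$, lifts to $\Stab(\sD)$. This gives the upper bound.

At $\rho$-length $s$ along a path starting from $\sigma$, the depth is at most $\delta(\sigma)+2s$ by \eqref{eq_depth_lipschitz}. Integrating \eqref{eq_comparison} gives \eqref{eq_distance}. So $d_\kappa$ is a distance.

By \eqref{eq_distance}, a $d_\kappa$-Cauchy sequence is $d_\rho$-bounded. It therefore has bounded depth, and by \eqref{eq_distance} again it is $d_\rho$-Cauchy. A subsequence lies on a path of finite $\rho$-length, which has a lift with $\int\norm{Z'_s}_{\sigma_s}ds<\infty$. By Lemma \ref{lem_lipschitz}, the norms along this lift are uniformly equivalent. So $Z_s$ converges, and a tail of the lift stays in a compact part of one of the charts in (S1). Hence the sequence converges.
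\end{proof}

\begin{corollary}
Let $\sN$ be as in Theorem \ref{thm_hyperbolic}, and let $B$ be a smooth curve of genus $g$ with $n$ punctures. If the universal cover of $B$ has a non-constant holomorphic map to $\sN$, then $2g-2+n>0$.
\end{corollary}

\begin{proof}
Otherwise, the universal cover is $\C$ or $\mathbb P^1$.
\end{proof}

Thus a non-constant multivalued family in $\sN$ over $\mathbb P^1$ has at least three singular points. This is the number in the mirror family of the quintic.

\begin{thm}\label{thm_monodromy}
Let $\sN$ be as in Theorem \ref{thm_hyperbolic}, and let $\Phi\in\Aut(\sD)$. Let $f\colon\HH\to\sN$ be holomorphic, with $f(z+1)=\Phi f(z)$.
\begin{enumerate}[(i)]
\item Over $\im z>1$, the map $f$ lifts to a family $\sigma_z$ of bounded speed with $\sigma_{z+1}=\Phi\sigma_z$. If $\Phi$ acts on $V$ as $e^T$, then $Z_z=e^{zT}F(e^{2\pi iz})$, where $F$ is meromorphic at $0$.
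\item For every $\sigma$ lying over $\sN$ and every $E\neq0$,
\[ \lim_{l\to\pm\infty}\frac1{\abs l}\log m_\sigma(\Phi^lE)=0. \]
The eigenvalues of $\Phi$ on $\Lambda$ are roots of unity.
\end{enumerate}
\end{thm}

\begin{proof}
Write $y=\im z$ and $q=e^{2\pi iz}$. The functions $\rho(f'(z))$ and $\delta(f(z))$ depend only on $q$. Theorem \ref{thm_schwarz}, applied to the disc of radius $y$ around $z$, gives
\[ \rho(f'(z))\leq\frac{C(1+\delta(f(z)))}y. \]
By \eqref{eq_depth_lipschitz} and Gr\"onwall's inequality, $\delta(f(z))$ and $\rho(f'(z))$ are $O(y^{2C})$ for $y\geq1$. So the subharmonic function $\log\rho(f')$ is bounded above by $O(\log\log\abs{1/q})$ near $q=0$. Such a singularity is removable. Hence $\rho(f')\leq L$ on $y\geq1$, for some $L>0$.

Principal $\C$-bundles on the punctured disc are trivial, so $f$ has a lift with $\sigma_{z+1}=\Phi\sigma_z$. Consider the holomorphic functions $\gamma$ on $y>1$ with $\norm{Z'_z-\gamma Z_z}_z\leq3L$. They form a convex set, which is compact by Montel's theorem and invariant under $z\mapsto z+1$. It is non-empty, by Lemma \ref{lem_normalization} on discs exhausting the half-plane and Montel's theorem again. Averaging over translations gives a periodic element $\gamma$. After subtracting a constant, $\gamma$ has a periodic primitive. Acting by the negative of this primitive gives an equivariant lift of bounded speed.

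By Lemma \ref{lem_lipschitz}, $Z_z$ grows at most exponentially in $y$ on the strip $0\leq\re z\leq1$. So the periodic function $e^{-zT}Z_z$ is bounded by a power of $\abs{1/q}$. This proves (i).

For (ii), apply Section \ref{sec_micro} to the families $\zeta\mapsto\sigma_{in+\zeta}$, and let $S$ be their spectrum. For $\lambda\in S$, let $s_\lambda(\zeta)$ be the least mass of a stable object $A$ at $\zeta$ with $\re(p_\lambda(\partial)Z_\zeta(A)/Z_\zeta(A))\geq1/2$. Equivariance gives $s_\lambda(1)=s_\lambda(0)$. Lemma \ref{lem_decay}(v) gives
\[ s_\lambda(1)\leq(\abs{e^\lambda}+o(1))\,s_\lambda(0),\qquad s_\lambda(0)\leq(\abs{e^{-\lambda}}+o(1))\,s_\lambda(1). \]
So $\abs{e^\lambda}=1$ for all $\lambda\in S$.

Fix $\eps>0$. By Lemma \ref{lem_decay}(i) with $h=\pm1$, and by (S2), there is an $n$ with $m_{\sigma_{in}}(\Phi^{\pm1}E)\leq e^\eps m_{\sigma_{in}}(E)$ for all $E$. Masses at $\sigma$ and at $\sigma_{in}$ agree up to a bounded factor, and they are bounded below. The first claim of (ii) follows. Since $\abs{[\Phi^lE]}_\sigma\leq m_\sigma(\Phi^lE)$, all eigenvalues of $\Phi$ on $\Lambda$ have modulus at most $1$. They are non-zero, so they are roots of unity by Kronecker's theorem.
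\end{proof}

\end{document}
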